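\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Claim}{Claim}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\Sph{\mathbb S}
\def\xX{\mathscr X}
\def\cU{\mathcal U}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\si{\sigma}
\def\vep{\varepsilon}
\def\Cl{\operatorname{Cl}}
\def\ind{\operatorname{Ind}}
\def\sv{\operatorname{sv}}
\def\Sin{\Sigma^{\mathrm{in}}}
\def\Sout{\Sigma^{\mathrm{out}}}

\title{Singular chain recurrence classes and\\ the weak Palis conjecture for flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

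\begin{abstract}
For a $C^1$ generic vector field, every nontrivial chain recurrence class with a singularity is accumulated at each of its points by horseshoes, and it contains a periodic orbit after an arbitrarily small perturbation. The class need not be Lyapunov stable, and homoclinic tangencies are allowed. As a consequence, the $C^1$ weak Palis conjecture holds for flows in every dimension: any vector field can be approximated by one that is Morse-Smale or has a horseshoe.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed manifold of dimension $d\ge3$ and let $\xX^1(M)$ be the space of $C^1$ vector fields on $M$. Two disjoint open subsets of this space are classical. The set $\mathcal{MS}$ of \emph{Morse-Smale} vector fields consists of those whose chain recurrence set is a finite union of hyperbolic \emph{critical elements} (singularities and periodic orbits), with transverse invariant manifolds. The set $\mathcal{HS}$ consists of the vector fields for which some hyperbolic periodic orbit has a transverse homoclinic orbit. By the Birkhoff-Smale theorem, these are the vector fields with a horseshoe. The \emph{weak Palis conjecture} \cite{Pa} states that $\mathcal{MS}\cup\mathcal{HS}$ is dense.

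For $C^1$ diffeomorphisms, the conjecture was proved by Pujals and Sambarino \cite{PS} on surfaces, by Bonatti, Gan and Wen \cite{BGW} in dimension three, and by Crovisier \cite{Cr} in general. Xiao and Zheng \cite{XZ} adapted Crovisier's central models to flows without singularities. When singularities are present, the conjecture was proved in dimension three by Gan and Yang \cite{GY}. See \cite{XZh} for a discussion of central models for singular flows in higher dimensions.

The remaining problem concerns chain recurrence classes. Two points lie in the same \emph{chain recurrence class} if, for every $\vep>0$, each can be joined to the other by an $\vep$-pseudo-orbit. A class is \emph{nontrivial} if it is not a single critical element, and the class of a singularity $\si$ is denoted by $C(\si)$. The \emph{homoclinic class} $H(P)$ of a hyperbolic periodic orbit $P$ is the closure of $W^s(P)\pitchfork W^u(P)$, and it is nontrivial exactly when $P$ has a transverse homoclinic orbit. To prove the conjecture, one has to obtain a nontrivial homoclinic class from a nontrivial class $C(\si)$ of a generic vector field.

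In dimension three such a class is Lyapunov stable for $X$ or for $-X$, that is, forward orbits which start close enough to it remain close to it. This is no longer true in higher dimensions. Gan, Yang and Zheng \cite[Theorem A]{GYZ} settled the Lyapunov stable case of the conjecture in all dimensions. They proved that if $X$ is generic and away from homoclinic tangencies, then its nontrivial Lyapunov stable classes contain periodic orbits, and hence are homoclinic classes. The other results that we know in higher dimensions assume some form of hyperbolicity. Sectional hyperbolic classes are treated in \cite{PYY,CY} when they are Lyapunov stable and in the recent preprint \cite{RV} when they are not, and star flows are treated in \cite{PYY2}.

Our main result applies to every nontrivial class with a singularity. We write $\si_Y$ for the continuation of a hyperbolic singularity $\si$ to a nearby vector field $Y$.

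\begin{TheoremA}[Main Theorem]
Let $X\in\xX^1(M)$ be $C^1$ generic and let $\si$ be a singularity such that $C(\si)$ is nontrivial.
\begin{enumerate}
\item For every neighborhood $U$ of $C(\si)$ and every open set $O$ that meets $C(\si)$, the vector field $X$ has a nontrivial homoclinic class which is contained in $U$ and meets $O$.
\item For a dense set of vector fields $Y$ in a neighborhood of $X$, the class $C(\si_Y)$ contains a hyperbolic periodic orbit.
\end{enumerate}
\end{TheoremA}

Together with the non-singular case \cite{XZ}, this proves the conjecture.

\begin{TheoremB}
On every closed manifold $M$ of dimension $d\ge 3$, the set $\mathcal{MS}\cup\mathcal{HS}$ is open and dense in $\xX^1(M)$.
\end{TheoremB}

\begin{Corollary}
For $X$ in an open and dense subset of $\xX^1(M)$, the following are equivalent: $X$ is Morse-Smale; $X$ has zero topological entropy; $X$ has finitely many periodic orbits.
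\end{Corollary}

Theorem A drops both hypotheses of the theorem of Gan, Yang and Zheng, and Theorem B extends their case of the conjecture to all cases. We point out that Theorem A does not say that $C(\si)$ is itself a homoclinic class of $X$, so their theorem is not a formal consequence of ours. Cases in which we do obtain that conclusion are given in the next section.

\section{More results and discussions}

The \emph{index} of a hyperbolic singularity is $\ind(\si)=\dim W^s(\si)$, and that of a hyperbolic periodic orbit is $\ind(P)=\dim W^s(P)-1$. The \emph{saddle value} $\sv(\si)$ of a saddle is the sum of the largest negative and the smallest positive real part of the eigenvalues of $DX(\si)$.

\begin{TheoremC}
Let $X$ be $C^1$ generic. A nontrivial chain recurrence class $C$ of $X$ is a homoclinic class in each of the following cases:
\begin{enumerate}
\item $C$ contains singularities $\rho,\si$ with $\ind(\rho)<\ind(\si)$, and $\sv(\si)>0$ or $\sv(\rho)<0$;
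\item $C$ contains singularities of three different indices;
\item $C$ is Lyapunov stable, and it contains a singularity with negative saddle value or two singularities with different indices.
\end{enumerate}
\end{TheoremC}

Again there is no assumption on tangencies. We leave the general case open.

\begin{Question}
For a $C^1$ generic vector field, is every nontrivial chain recurrence class with a singularity a homoclinic class?
\end{Question}

A \emph{loop} of a singularity $\si$ is a regular orbit in $W^u(\si)\cap W^s(\si)$. The proofs use neither dominated splittings nor invariant measures. Their ingredients are the following.
\begin{itemize}
\item If $C(\si)$ is nontrivial for a generic $X$, then vector fields with a loop are dense in a whole neighborhood of $X$. The use of such loops to study the class is taken from \cite{GY,GYZ}.
\item Unfolding a loop creates a hyperbolic periodic orbit. This is due to Shilnikov \cite{Sh1,Sh2}, as is the method of writing the return map in cross form. Our treatment of complex eigenvalues is in the spirit of Ovsyannikov and Shilnikov \cite{OS}. We give proofs because we need specific information on invariant manifolds.
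\item The new step is Lemma \ref{lem:key}. Since loops remain dense after a given loop has been unfolded, the unstable manifolds of nearby vector fields must approach $W^s(\si)$ at a point outside that loop, on the same side of the strong stable manifold. Its model is Peixoto's idea \cite{Pe} of stabilizing a separatrix on a surface by breaking a saddle connection.
\item At that point, Wen's uniform connecting lemma \cite{W} creates a cycle between $\si$ and the periodic orbit. Such singular cycles are a well-known source of horseshoes \cite{BLMP}.
\end{itemize}

Section \ref{s:prelim} lists the known results that we use. Section \ref{s:reduction} reduces Theorems A, B and C to Proposition \ref{prop:main}. Section \ref{s:loop} studies the unfolding of a loop, and Section \ref{s:proof} proves the proposition.

\section{Preliminaries on $C^1$ flows}\label{s:prelim}

The flow of $X$ is denoted by $\phi^X_t$. A point is \emph{non-critical} if it is neither singular nor periodic. We use freely the stable manifold theorem, the $\lambda$-lemma and the Kupka-Smale theorem \cite{PM}. We also use that chain recurrence classes of a flow are connected, and that a Hausdorff limit of chain transitive sets lies in a single class.

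\subsection{The connecting lemma}

We need the version of the connecting lemma of Hayashi \cite{H} and Wen-Xia \cite{WX} whose constants are valid for all nearby vector fields.

\begin{Lemma}[Wen \cite{W}]\label{lem:wen}
Let $z$ be a non-critical point of $Y\in\xX^1(M)$ and let $\cU$ be a neighborhood of $Y$. There are $\kappa>1$, $T>1$, $\delta_0>0$ and a neighborhood $\cU_1\subset\cU$ of $Y$ with the following property. Let $Z\in\cU_1$ and $0<\delta<\delta_0$, and let $p,q$ be points outside the tube
\[\Delta=\bigcup_{t\in[0,T]}B(\phi^Z_t(z),\delta).\]
If the forward $Z$-orbit of $p$ and the backward $Z$-orbit of $q$ both meet $B(z,\delta/\kappa)$, then there is $Z'\in\cU$, equal to $Z$ outside $\Delta$, such that $q$ is on the forward $Z'$-orbit of $p$.
\end{Lemma}

\begin{Corollary}\label{cor:connect}
Let $c,c'$ be hyperbolic critical elements of $Z$, possibly equal, contained in a compact invariant set $K$. Let $z\notin K$ be a non-critical point in $\Cl(W^u(c))\cap\Cl(W^s(c'))$. Then there is $Z'$ arbitrarily close to $Z$, equal to $Z$ near $K$, with a non-critical orbit in $W^u(c)\cap W^s(c')$. Moreover:
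\begin{enumerate}
\item if $\dim W^u(c)+\dim W^s(c')>d$, the intersection along this orbit can be made transverse;
\item if $Z$ has no such orbit, the new one can be made to pass arbitrarily close to $z$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Apply Lemma \ref{lem:wen} with $Y=Z$ and with $\delta$ so small that $\Delta$ misses a neighborhood $V$ of $K$. Choose $p\in W^u(c)$ with backward orbit in $V$ and $q\in W^s(c')$ with forward orbit in $V$, both on orbits that meet $B(z,\delta/\kappa)$. This gives the connection. Item 1 is obtained by a further perturbation in a flow box.

In item 2 the new orbit must meet $\Delta$. The difference $Z'-Z$ is bounded in the $C^1$ norm and vanishes outside $\Delta$, so it tends to zero uniformly as $\delta\to0$. Following the new orbit backward from $\Delta$ for a time at most $T$, we thus come arbitrarily close to $z$.
\end{proof}

\subsection{Simple singularities}\label{s:simple}

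The \emph{leading} eigenvalues of a hyperbolic singularity are those closest to the imaginary axis. We call the singularity \emph{simple} if, counted with multiplicity, they consist of one real eigenvalue (the \emph{real case}) or one pair of non-real eigenvalues (the \emph{complex case}). Each of the two cases is an open condition. A simple saddle has $\sv(\si)\neq0$, and $\sv(\si)>0$ means that the leading eigenvalues are stable.

Suppose that $\sv(\si)>0$, in the real case. The strong stable manifold $W^{ss}(\si)$ associated with the non-leading stable eigenvalues has codimension one in $W^s(\si)$. It cuts $W^s(\si)$ into two \emph{sides} $W^s_+(\si)$ and $W^s_-(\si)$. We include $W^{ss}(\si)$ in both, so that every loop lies in a side. Compact parts of the sides vary continuously with the vector field in the $C^1$ topology. In particular, they can be labelled consistently on a small open set of vector fields.

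\subsection{Generic results}

\begin{Lemma}\label{lem:generic}
A $C^1$ generic vector field $X$ has the following properties.
\begin{enumerate}
\item $X$ is Kupka-Smale and its singularities are simple. In particular, it has no loops.
\item For each singularity $\si$, the map $Y\mapsto C(\si_Y)$ is continuous at $X$.
\item For each singularity $\si$, one has $C(\si)\subset\Cl(W^u(\si))\cap\Cl(W^s(\si))$.
\item A chain recurrence class that contains a periodic orbit is a homoclinic class.
\end{enumerate}
\end{Lemma}

Item 1 is classical and item 2 follows from upper semi-continuity. Items 3 and 4 come from the connecting lemma for pseudo-orbits \cite{BC}. For flows, see \cite[Lemmas 3.12 and 3.13]{GYZ}.

The boundary of an open set is nowhere dense. Hence, given countably many open subsets of $\xX^1(M)$, a generic $X$ belongs to each of them whose closure contains $X$. We refer to this as the \emph{boundary argument}. It also applies to open conditions on continuations of singularities, since $\xX^1(M)$ has a countable basis.

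\begin{Lemma}\label{lem:loops}
Let $X$ be generic, let $C(\si)$ be nontrivial, and let $O$ be an open set that meets $C(\si)$. Then the vector fields $Y$ for which $\si_Y$ has a loop meeting $O$ are dense in a neighborhood of $X$.
\end{Lemma}

\begin{proof}
By continuity, $C(\si_Z)$ is nontrivial and meets $O$ for all $Z$ near $X$. Take such a $Z$ which is generic. Then $C(\si_Z)\cap O$ contains a non-critical point $z$. Indeed, otherwise Baire's theorem shows that one of the countably many critical elements has nonempty interior in $C(\si_Z)$. By invariance it would be open and closed in this connected set, which is impossible. Now use item 3 of Lemma \ref{lem:generic} and item 2 of Corollary \ref{cor:connect}, with $c=c'=\si_Z$ and $K=\{\si_Z\}$.
\end{proof}

The last result of this section is needed only for Theorem B.

\begin{Theorem}[Xiao-Zheng \cite{XZ}]\label{thm:xz}
For a generic $X\in\xX^1(M)\setminus\Cl(\mathcal{HS})$, every nontrivial chain recurrence class contains a singularity.
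\end{Theorem}

This combines two theorems of \cite{XZ}, both of which allow singularities elsewhere in $M$. As observed in \cite[Section 3]{XZ}, such an $X$ is away from homoclinic tangencies and heterodimensional cycles. A nontrivial non-singular class is not a homoclinic class, so it has no periodic orbit. By \cite[Theorem 2]{XZ}, it contains a minimal set on which the linear Poincar\'e flow is partially hyperbolic with one-dimensional center. By \cite[Theorem 3]{XZ}, this set lies in the closure of the nontrivial homoclinic classes of $X$, and there are none.

\section{A reduction of the main theorem}\label{s:reduction}

\begin{Proposition}[The Main Proposition]\label{prop:main}
Let $\cU\subset\xX^1(M)$ be a nonempty open set on which a simple saddle $\si$ with $\sv(\si)>0$ has a continuation with the same properties. Let $O\subset M$ be open. Assume that the vector fields $Y$ for which $\si_Y$ has a loop meeting $O$ are dense in $\cU$. Then every $Z$ in a dense subset of $\cU$ has a hyperbolic periodic orbit $P$ of index $\ind(\si)-1$ which meets $O$ and satisfies
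\begin{equation}\label{eq:cycle}
W^u(P)\pitchfork W^s(\si_Z)\neq\emptyset,\qquad W^u(\si_Z)\cap W^s(P)\neq\emptyset .
\end{equation}
\end{Proposition}

We first deduce the theorems from it.

\begin{proof}[Proof of Theorem A]
Since $C(\si)$ is nontrivial, $\si$ is a saddle. Reversing time if necessary, we assume that $\sv(\si)>0$. Let $O$ belong to a fixed countable basis of $M$ and meet $C(\si)$. By Lemma \ref{lem:loops}, Proposition \ref{prop:main} applies to a neighborhood of $X$. Since \eqref{eq:cycle} implies $P\subset C(\si_Z)$, we obtain item 2.

Let $\mathcal H(O)$ be the open set of vector fields having a hyperbolic periodic orbit which meets $O$ and has a transverse homoclinic orbit. Take $Z$ and $P$ as in the proposition, and a point $z\in W^u(\si_Z)\cap W^s(P)$. By \eqref{eq:cycle} and the $\lambda$-lemma, $z\in\Cl(W^u(P))$. Corollary \ref{cor:connect} with $c=c'=K=P$ gives $Z\in\Cl(\mathcal H(O))$. Hence $X\in\Cl(\mathcal H(O))$, and $X\in\mathcal H(O)$ by the boundary argument.

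Every $x\in C(\si)$ is therefore a limit of points $x_j$ in nontrivial homoclinic classes $H_j$ of $X$. Each Hausdorff limit of the sets $H_j$ contains $x$, so it is contained in $C(\si)$. Thus $H_j$ lies in any given neighborhood of $C(\si)$ when $j$ is large. This proves item 1.
\end{proof}

\begin{proof}[Proof of Theorem B]
Openness is classical. For density, it suffices to show that a generic $X\notin\Cl(\mathcal{HS})$ is Morse-Smale. By Theorem A and Theorem \ref{thm:xz}, every chain recurrence class of $X$ is a hyperbolic critical element. If there were infinitely many classes, a sequence of distinct ones would converge to a subset of another class. This is impossible, because a hyperbolic critical element is the maximal invariant set in some neighborhood. So the number of classes is finite. As $X$ is Kupka-Smale, it is Morse-Smale.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma \ref{lem:generic}, it suffices to find a periodic orbit in $C$.

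In case 1 we may assume that $\sv(\si)>0$, by reversing time and exchanging $\rho$ and $\si$ if necessary. We have $C\subset\Cl(W^u(\rho))\cap\Cl(W^s(\si))$ and $\dim W^u(\rho)+\dim W^s(\si)>d$. By Corollary \ref{cor:connect}, there are open sets arbitrarily close to $X$ on which $W^u(\rho)\pitchfork W^s(\si)\ne\emptyset$. In such a set, Lemma \ref{lem:loops} and Proposition \ref{prop:main} give $Z$ and $P$ satisfying \eqref{eq:cycle}. Let $\Theta$ be an orbit in $W^u(P)\pitchfork W^s(\si_Z)$ and let $z\in W^u(\si_Z)\cap W^s(P)$. The $\lambda$-lemma gives $z\in\Cl(W^u(\rho_Z))$, and $\dim W^s(P)=\ind(\si)$. Corollary \ref{cor:connect} with $K=\Cl(\Theta)\cup\{\rho_Z\}$ now gives a perturbation for which
\[W^u(\rho)\pitchfork W^s(P)\neq\emptyset\quad\text{and}\quad W^u(P)\pitchfork W^s(\si)\neq\emptyset .\]
The existence of such a periodic orbit is an open condition, so $X$ has one by the boundary argument. It lies in $C$, because $\rho,\si\in C$.

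In case 2, the singularity of intermediate index has nonzero saddle value. So case 1 applies to it and one of the other two.

In case 3, if all saddle values are positive, then case 1 applies. Otherwise take $\si\in C$ with $\sv(\si)<0$. Proposition \ref{prop:main} for the reversed flow and the boundary argument give a periodic orbit $P$ of $X$ with $W^u(\si)\pitchfork W^s(P)\neq\emptyset$. By Lyapunov stability, $P\subset\Cl(W^u(\si))\subset C$.
\end{proof}

\section{Unfolding a loop}\label{s:loop}

In this section $\si$ is a simple saddle with $\sv(\si)>0$. We put $s=\ind(\si)$ and $u=d-s$. The values $s=1$ and $u=1$ are allowed; the corresponding spheres below then have dimension zero.

\subsection{Nondegenerate loops}

Let $Y$ be a $C^\infty$ vector field with a loop $\Gamma$ of $\si$. Suppose that, in a smooth chart centered at $\si$, it has the form
\[\dot x=Bx,\qquad \dot v=Av,\qquad (x,v)\in\RR^s\times\RR^u,\]
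where $B$ is the stable part and $A$ the unstable part. Let $-\lambda$ be the real part of the leading eigenvalues, $E^c\subset\RR^s$ their eigenspace, and $\Pi:\RR^s\to E^c$ the spectral projection. There is $\beta>\lambda$ such that
\begin{equation}\label{eq:rates}
\|e^{tB}(\mathrm{Id}-\Pi)\|+\|e^{-tA}\|=O(e^{-\beta t})\qquad\text{as }t\to+\infty .
\end{equation}

Choose Euclidean norms for which $|x|$ has negative derivative and $|v|$ has positive derivative along orbits, wherever they are nonzero. After rescaling, the box $Q=\{|x|\le1,\ |v|\le1\}$ lies in the chart, and $\Gamma\cap Q$ consists of two half-orbits, one in $\{x=0\}$ and one in $\{v=0\}$. Consider the cross-sections
\[\Sin=\Sph^{s-1}\times\{|v|<1\},\qquad \Sout=\{|x|<1\}\times\Sph^{u-1}.\]
For $\eta\in\Sph^{s-1}$, $\theta\in\Sph^{u-1}$ and $t>0$, there is an orbit segment of duration $t$ in $Q$
\begin{equation}\label{eq:passage}
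\text{from }(\eta,e^{-tA}\theta)\in\Sin\quad\text{to }(e^{tB}\eta,\theta)\in\Sout .
\end{equation}
Every $(x,\theta)\in\Sout$ with $x\neq0$ is the endpoint of such a segment, and $t\to\infty$ as $x\to0$.

The loop leaves $Q$ at a point $(0,\theta_0)$ and comes back at a point $y_0=(\eta_0,0)$. Let $G=(G^s,G^u)$ be the holonomy along this arc, from a neighborhood of $(0,\theta_0)$ in $\Sout$ to $\Sin$. We call the pair $(Y,\Gamma)$ \emph{nondegenerate} if, in addition to the above,
\begin{itemize}
\item[(N1)] $\Pi\eta_0\ne0$;
\item[(N2)] $DG^u(0,\theta_0)$ is injective on $\{0\}\times T_{\theta_0}\Sph^{u-1}$, and it maps $E^c\times T_{\theta_0}\Sph^{u-1}$ onto $\RR^u$.
\end{itemize}

\begin{Lemma}\label{lem:nondeg}
Let $Y_0\in\xX^1(M)$ have a loop $\Gamma_0$ of $\si$ which meets an open set $O$. Then there is a nondegenerate pair $(Y,\Gamma)$ with $Y$ arbitrarily $C^1$ close to $Y_0$ and $\Gamma\cap O\neq\emptyset$. In the real case, if $\Gamma_0\subset W^s_+(\si)$, one can also require $\Gamma\subset W^s_+(\si_Y)$.
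\end{Lemma}

\begin{proof}
Take smooth vector fields $Y_j\to Y_0$ which coincide, near $\si$ and in a fixed chart, with the linear part of $Y_0$. Fix $p\in\Gamma_0\cap O$. Compact parts of the invariant manifolds vary continuously. So there are points $p_j\to p$ in $W^u(\si,Y_j)$ and $q_j\to\phi_1^{Y_0}(p)$ in $W^s(\si,Y_j)$, where $q_j$ is in the prescribed side in the real case. The backward orbit of $p_j$ and the forward orbit of $q_j$ avoid a fixed small neighborhood of the arc $\phi^{Y_0}_{[1/3,2/3]}(p)$. A smooth perturbation in this neighborhood, of $C^1$ size tending to zero, joins $p_j$ to $q_j$.

Fix $j$ large. By smooth perturbations in a flow box outside $Q$, we can compose the germ $G$ with any diffeomorphism $C^\infty$ close to the identity. A small rotation of the variable $\eta$ gives (N1), and it can be chosen to keep the loop in the prescribed side. Since $DG$ is invertible, a generic linear map close to the identity, in a chart centered at the new point $y_0$, then gives (N2).
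\end{proof}

\subsection{The return map}

Fix a nondegenerate pair $(Y,\Gamma)$. By (N2), there are linear coordinates $v=(v_1,v_2)\in\RR\times\RR^{u-1}$ such that, writing $G^u=(G^u_1,G^u_2)$, the derivative $\partial_\theta G^u_2(0,\theta_0)$ is invertible. For $(x,v)$ near zero, let $\theta=g(x,v)$ be the solution near $\theta_0$ of $G_2^u(x,\theta)=v_2$. Put
\[h(x,v)=G^s(x,g(x,v)),\qquad F(x,v)=G^u_1(x,g(x,v))-v_1,\qquad \ell=\partial_xF(0,0).\]
The maps $g,h,F$ are smooth, and their values at $(0,0)$ are $\theta_0,\eta_0,0$. The linear form $\ell$ does not vanish identically on $E^c$. Otherwise $(1,0)\in\RR\times\RR^{u-1}$ would not be in the image of $E^c\times T_{\theta_0}\Sph^{u-1}$ under $DG^u$, contrary to (N2). In the real case we choose the sign of $v_1$ so that $\ell(\Pi\eta_0)>0$.

A perturbation in a flow box outside $Q$ gives a smooth family $Y^\mu$, with $Y^0=Y$, whose holonomy on a fixed neighborhood of $(0,\theta_0)$ is $G_\mu=(G^s,G_1^u-\mu,G^u_2)$. For $(x,v,\mu)$ near zero and $\theta$ near $\theta_0$, we have
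\begin{equation}\label{eq:global}
G_\mu(x,\theta)=(\eta,v)\iff \theta=g(x,v),\quad \eta=h(x,v),\quad F(x,v)=\mu .
\end{equation}
Let $T_\mu$ be the passage \eqref{eq:passage} followed by $G_\mu$. It is a smooth Poincar\'e map of $Y^\mu$, defined on an open subset of $\Sin$.

Put $\tau_n=n$ in the real case. In the complex case put $\tau_n=2\pi n/\omega$, where $-\lambda\pm i\omega$ are the leading eigenvalues and $\omega>0$. Let $\vep_n=e^{-\lambda\tau_n}$. By \eqref{eq:rates},
\begin{equation}\label{eq:rescale}
\vep_n^{-1}e^{\tau_nB}\to\Pi,\qquad \vep_n^{-1}e^{-\tau_nA}\to0 .
\end{equation}
We call $(\eta_*,r_*,m_*)\in\Sph^{s-1}\times\RR\times\RR$ a \emph{regular triple} if $r_*$ is a simple zero of the function $r\mapsto\ell(e^{rB}\Pi\eta_*)-m_*$.

\begin{Lemma}\label{lem:cross}
Let $(\eta_*,r_*,m_*)$ be a regular triple. There are closed balls $D^s\subset\Sph^{s-1}$, $D^u\subset\RR^u$, $I\subset\RR$, centered at $\eta_*$, $0$, $m_*$, and, for $n$ large, $C^1$ maps
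\[(f_n,k_n):D^s\times D^u\times I\to\Sph^{s-1}\times\RR^u\]
which converge in the $C^1$ topology to the constant $(\eta_0,0)$ and satisfy
\begin{equation}\label{eq:cross}
T_{\vep_nm}\big(\eta,\vep_nk_n(\eta,w,m)\big)=\big(f_n(\eta,w,m),\vep_nw\big).
\end{equation}
The corresponding orbit segments converge to $\Cl(\Gamma)$ in the Hausdorff topology as $n\to\infty$ and $\eta\to\eta_0$, uniformly in $w$ and $m$.
\end{Lemma}

\begin{proof}
By \eqref{eq:rescale}, the functions
\[\cF_n(r,\eta,w)=\vep_n^{-1}F\big(e^{(\tau_n+r)B}\eta,\vep_nw\big)\]
converge, in the $C^1$ topology on compact sets, to
\[\cF(r,\eta,w)=\ell(e^{rB}\Pi\eta)+\partial_vF(0,0)w.\]
Choose a compact interval $J$ around $r_*$, and then $D^s,D^u,I$, so that $\partial_r\cF$ does not vanish on $J\times D^s\times D^u$ and $\cF-m$ has opposite signs at the two ends of $J$. The same holds for $\cF_n$ when $n$ is large. Hence the equation $\cF_n=m$ has a unique solution $r=r_n(\eta,w,m)$ in $J$, and the functions $r_n$ are bounded in the $C^1$ norm. With $t=\tau_n+r_n$ and $x=e^{tB}\eta$, define
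\[f_n=h(x,\vep_nw),\qquad k_n=\vep_n^{-1}e^{-tA}g(x,\vep_nw).\]
Their $C^1$ convergence follows from \eqref{eq:rescale}, and \eqref{eq:cross} follows from \eqref{eq:passage} and \eqref{eq:global}. The last assertion holds because $t\to\infty$ and the exit point $(x,g(x,\vep_nw))$ tends to $(0,\theta_0)$.
\end{proof}

\subsection{Periodic orbits and their invariant manifolds}

We fix a regular triple $(\eta_0,r_0,m_0)$ as follows.
\begin{itemize}
\item In the real case, $r_0=0$ and $m_0=\ell(\Pi\eta_0)>0$.
\item In the complex case, $\ell(e^{rB}\Pi\eta_0)=ce^{-\lambda r}\cos(\omega r+\varphi)$ with $c\ne0$. We take $m_0=0$ and let $r_0$ be a zero of this function.
\end{itemize}
Let $D^s,D^u,I,f_n,k_n$ be given by Lemma \ref{lem:cross} for this triple.

\begin{Lemma}\label{lem:periodic}
For $n$ large and $m\in I$, the vector field $Y^{\vep_nm}$ has a hyperbolic periodic orbit $P_{n,m}$ of index $s-1$ with the following properties.
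\begin{enumerate}
\item $W^s(P_{n,m})$ contains a graph $\{(\eta,\vep_nw^s_{n,m}(\eta)):\eta\in D^s\}$, where $w^s_{n,m}(\eta)$ is continuous in $(\eta,m)$ and tends uniformly to zero as $n\to\infty$.
\item $W^u(P_{n,m})$ meets $W^s(\si)$ transversely along an orbit $\Theta_{n,m}$.
\item Both $P_{n,m}$ and $\Cl(\Theta_{n,m})$ converge to $\Cl(\Gamma)$ as $n\to\infty$, uniformly in $m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We omit $n$ and $m$, and write $T$ for $T_{\vep_nm}$ in the coordinates $(a,b)=(\eta,v/\vep_n)$. Identify $D^s$ with a Euclidean ball and use the maximum norm on $D=D^s\times D^u$. For $n$ large, $(f,k)$ maps $D$ into its interior and its derivative has norm at most $1/4$. By \eqref{eq:cross}, a sequence $(a_j,b_j)$ in $D$ is an orbit of $T$ provided that
\begin{equation}\label{eq:seq}
(a_{j+1},b_j)=(f,k)(a_j,b_{j+1}).
\end{equation}
In particular, the fixed point $(a^*,b^*)$ of the contraction $(f,k)$ is fixed by $T$. Let $P$ be its orbit under the flow.

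To check hyperbolicity, write \eqref{eq:cross} as $T\circ\Psi_1=\Psi_2$, where $\Psi_1(a,b)=(a,k(a,b))$ and $\Psi_2(a,b)=(f(a,b),b)$. A vector in the kernel of $D\Psi_1$ is also in the kernel of $D\Psi_2$, so both of its components vanish. Thus $D\Psi_1$ is invertible. If $\zeta$ is an eigenvalue of $DT(a^*,b^*)$, there is therefore a nonzero complex vector $\xi=(\xi^s,\xi^u)$ with
\[(Df\,\xi,\ \xi^u)=\zeta\,(\xi^s,\ Dk\,\xi).\]
For $|\zeta|=1$ this gives $|\xi^s|=|Df\,\xi|$ and $|\xi^u|=|Dk\,\xi|$, which contradicts the bound on the derivative. So $P$ is hyperbolic.

If $a_0$ is prescribed, the system \eqref{eq:seq} for $j\ge0$ is a fixed point equation for a $C^1$ contraction on sequences, with the supremum norm. The same is true of the system for $j\le-1$ if $b_0$ is prescribed. Each system thus has a unique solution, which is a $C^1$ function of the prescribed value and of $m$. The distances $e_j$ from $(a_{j+1},b_j)$ to $(a^*,b^*)$ are bounded and satisfy $e_j\le\frac14\max(e_{j-1},e_{j+1})$. Taking upper limits, we see that the two solutions converge to $(a^*,b^*)$, as $j\to+\infty$ and $j\to-\infty$ respectively.

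We have obtained a $C^1$ graph $b=w^s(a)$ over $D^s$ in the stable manifold of the fixed point, and a $C^1$ graph $a=w^u(b)$ over $D^u$ in its unstable manifold. Their dimensions $s-1$ and $u$ add up to $\dim\Sin$. Hence these are the dimensions of the two manifolds, and $\ind(P)=s-1$. The values of $w^s$ are values of $k_n$, which proves item 1.

The unstable graph is transverse to $\{b=0\}\subset W^s(\si)$ at the point $(w^u(0),0)$. The orbit $\Theta$ of this point gives item 2. Finally, $P$ and the backward half of $\Theta$ are unions of segments as in Lemma \ref{lem:cross}. Their initial coordinates $\eta$ are values of $f_n$, and so tend uniformly to $\eta_0$. The forward half of $\Theta$ lies in $Q\cap\{v=0\}$ and starts at a point that tends to $y_0$. This proves item 3.
\end{proof}

In the real case we use only the value $m=m_0$, and we write
\[\mu_n=\vep_nm_0>0,\qquad Y_n=Y^{\mu_n},\qquad P_n=P_{n,m_0},\qquad\Theta_n=\Theta_{n,m_0}.\]
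The closed hemisphere
\[S^+=\{(\eta,0)\in\Sin:\ \ell(\Pi\eta)\ge0\}\]
is a fundamental domain of the side of $W^s(\si)$ that contains $\Gamma$. Note that $S^+\cap\Cl(\Gamma)=\{y_0\}$.

\begin{Lemma}\label{lem:side}
In the real case, for every $y\in S^+$ the distance from $y$ to $W^s(P_n)$ tends to zero.
\end{Lemma}

\begin{proof}
The set of points with this property is closed. So we may assume that $y=(\eta_*,0)$ with $\ell(\Pi\eta_*)>0$. Define $r_*$ by $e^{-\lambda r_*}\ell(\Pi\eta_*)=m_0$. Then $(\eta_*,r_*,m_0)$ is a regular triple. Let $\tilde D^u,\tilde f_n,\tilde k_n$ be given for it by Lemma \ref{lem:cross}. For $n$ large, $\tilde f_n$ takes values in $D^s$, and
\[w\mapsto w^s_{n,m_0}\big(\tilde f_n(\eta_*,w,m_0)\big)\]
is a continuous map from $\tilde D^u$ to itself. By Brouwer's theorem it has a fixed point $w_n$. By \eqref{eq:cross}, the map $T_{\mu_n}$ sends the point $(\eta_*,\vep_n\tilde k_n(\eta_*,w_n,m_0))$ into the stable graph of $P_n$. This point converges to $y$.
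\end{proof}

\section{Proof of the main proposition}\label{s:proof}

\subsection{Idea of the proof}

The hypothesis of Proposition \ref{prop:main} passes to nonempty open subsets of $\cU$. It is therefore enough to find one suitable $Z\in\cU$, and we may shrink $\cU$. In particular, we assume that the same case, real or complex, holds on all of $\cU$.

Lemma \ref{lem:periodic} provides the first intersection in \eqref{eq:cycle}. In the complex case, the second one occurs within the family $Y^\mu$. In the real case we create it with the connecting lemma, at a point of $S^+$ that is approached by unstable manifolds of $\si$. This point must differ from $y_0$, since otherwise the perturbation could destroy $P_n$. If $y_0$ were the only such point, then any orbit of $W^u(\si)$ arriving close enough to $S^+$ would have to follow $\Gamma$ forever in the past, and this is absurd.

\subsection{The complex case}

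By Lemma \ref{lem:nondeg}, there is a nondegenerate pair $(Y,\Gamma)$ with $Y\in\cU$ and $\Gamma\cap O\ne\emptyset$. Put $m_n(w)=\vep_n^{-1}F(0,\vep_nw)$. Then $|m_n(w)|=O(|w|)$, uniformly in $n$. As $I$ is centered at $m_0=0$, there is a closed ball $D'\subset\RR^u$ around zero with $m_n(D')\subset I$ for all large $n$. For $n$ large,
\[w\mapsto w^s_{n,m_n(w)}\big(h(0,\vep_nw)\big)\]
is a continuous map from $D'$ to itself. Let $w$ be a fixed point, and put $m=m_n(w)$ and $\mu=\vep_nm$. By \eqref{eq:global},
\[\big(h(0,\vep_nw),\vep_nw\big)=G_\mu\big(0,g(0,\vep_nw)\big).\]
For the vector field $Y^\mu$, the left side lies in $W^s(P_{n,m})$ and the right side lies in $W^u(\si)$. If $n$ is large, then $Y^\mu\in\cU$ and $P_{n,m}$ meets $O$. With Lemma \ref{lem:periodic}, this proves the proposition in the complex case.

\subsection{The real case: a second point on the same side}

Shrink $\cU$ so that the sides of $W^s(\si_Z)$ are labelled consistently for $Z\in\cU$. Let $\mathcal L_\pm$ be the set of $Z\in\cU$ having a loop that meets $O$ and lies in $W^s_\pm(\si_Z)$. The union of these two sets is dense in $\cU$, so they cannot both be nowhere dense. After shrinking $\cU$ again and exchanging the labels if necessary, we may assume that
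\begin{equation}\label{eq:dense}
\mathcal L_+\text{ is dense in }\cU .
\end{equation}
By Lemma \ref{lem:nondeg}, there is a nondegenerate pair $(Y,\Gamma)$ with $Y\in\cU$, $\Gamma\subset W^s_+(\si_Y)$ and $\Gamma\cap O\neq\emptyset$. We use the notation of Section \ref{s:loop} for this pair, with $n$ so large that $Y_n\in\cU$. Define
\[\cA_n=\Big\{\lim_{j\to\infty}z_j:\ z_j\in W^u(\si_{Z_j})\text{ for some sequence }Z_j\to Y_n\text{ in }\xX^1(M)\Big\}.\]
This set is compact and invariant under the flow of $Y_n$, in both directions of time. By compactness of $M$, every neighborhood of $\cA_n$ contains $W^u(\si_Z)$ for all $Z$ close enough to $Y_n$. Moreover,
\begin{equation}\label{eq:meets}
\cA_n\cap S^+\neq\emptyset .
\end{equation}
Indeed, by \eqref{eq:dense} there are $Z_j\to Y_n$ with loops in $W^s_+(\si_{Z_j})$. Each loop crosses $\Sin$ in the positive half of the local stable manifold of $\si_{Z_j}$, and these crossing points accumulate on $S^+$.

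\begin{Lemma}\label{lem:key}
There is $y\in S^+\setminus\{y_0\}$ such that every neighborhood of $y$ meets $\cA_n$ for infinitely many $n$.
\end{Lemma}

\begin{proof}
Suppose not. Since $S^+$ is compact, the following then holds along any sequence of indices $n\to\infty$:
\begin{equation}\label{eq:only}
q_n\in\cA_n\ \text{ and }\ \operatorname{dist}(q_n,S^+)\to0\quad\Longrightarrow\quad q_n\to y_0 .
\end{equation}
Fix $L>0$ such that, near the origin,
\begin{equation}\label{eq:taylor}
|F(x,v)-\ell(x)|\le L(|x|^2+|v|).
\end{equation}
Let $N\subset\Sph^{s-1}$ be a closed ball around $\eta_0$ with $N\times\{0\}\subset S^+$, and put
\[R_n=N\times\{|v|\le\mu_n/2L\}\subset\Sin .\]
We write $\operatorname{Int}R_n$ for its interior in $\Sin$. By \eqref{eq:meets} and \eqref{eq:only}, the set $\cA_n$ meets $\operatorname{Int}R_n$ for $n$ large.

\begin{Claim}
For $n$ large, the backward $Y_n$-orbit of every point of $\cA_n\cap R_n$ meets $\operatorname{Int}R_n$ at some time smaller than $-1$.
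\end{Claim}

\begin{proof}[Proof of the claim]
It suffices to consider an arbitrary sequence $q_n=(\eta_n,v_n)\in\cA_n\cap R_n$ and to prove the assertion for its terms with $n$ large. By \eqref{eq:only}, $q_n\to y_0$. Hence $q_n=G_{\mu_n}(x_n,\theta_n)$ with $(x_n,\theta_n)\to(0,\theta_0)$, and $F(x_n,v_n)=\mu_n$ by \eqref{eq:global}. Since $L|v_n|\le\mu_n/2$, inequality \eqref{eq:taylor} gives
\begin{equation}\label{eq:ell}
|\ell(x_n)-\mu_n|\le\tfrac12\mu_n+L|x_n|^2 .
\end{equation}
In particular $x_n\neq0$. So $x_n=e^{t_nB}\eta_n'$ with $\eta'_n\in\Sph^{s-1}$ and $t_n\to\infty$. By \eqref{eq:passage}, the backward orbit of $q_n$ contains the point
\[q_n'=(\eta_n',e^{-t_nA}\theta_n)\in\cA_n\cap\Sin .\]
By \eqref{eq:rates}, we have $e^{\lambda t_n}\ell(x_n)=\ell(\Pi\eta'_n)+o(1)$ and $e^{\lambda t_n}|x_n|^2=o(1)$. Multiplying \eqref{eq:ell} by $e^{\lambda t_n}$, we get
\[\tfrac12\mu_ne^{\lambda t_n}-o(1)\ \le\ \ell(\Pi\eta_n')\ \le\ \tfrac32\mu_ne^{\lambda t_n}+o(1).\]
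As $\mu_n>0$, the left inequality shows that $\operatorname{dist}(q'_n,S^+)\to0$. Using \eqref{eq:only} again, we obtain $\eta'_n\to\eta_0$, and so $\ell(\Pi\eta_n')\to m_0>0$. The right inequality now gives $e^{-\lambda t_n}=O(\mu_n)$. Therefore
\[|e^{-t_nA}\theta_n|=O(e^{-\beta t_n})=o(\mu_n),\]
and $q_n'\in\operatorname{Int}R_n$ for $n$ large.
\end{proof}

Fix a large $n$. The section $\Sin$ is transverse to the flow and $\cA_n\cap R_n$ is compact. So the conclusion of the claim remains true for all points of an open neighborhood $W$ of $\cA_n\cap R_n$ and all vector fields $Z$ close to $Y_n$. The set $W\cup(M\setminus R_n)$ is a neighborhood of $\cA_n$, so for $Z$ close to $Y_n$ we also have $W^u(\si_Z)\cap R_n\subset W$.

By induction, the backward $Z$-orbit of any point of $W^u(\si_Z)\cap R_n$ returns to $R_n$ at times tending to $-\infty$. But this orbit converges to $\si_Z$, which is outside the compact set $R_n$. Hence $W^u(\si_Z)\cap R_n=\emptyset$ for every $Z$ close to $Y_n$.

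On the other hand, $\cA_n$ contains a point of $\operatorname{Int}R_n$. By the definition of $\cA_n$ and transversality, $W^u(\si_Z)$ crosses $R_n$ for some $Z$ arbitrarily close to $Y_n$. This contradiction proves the lemma.
\end{proof}

\subsection{Finishing the proof}

Let $y$ be given by Lemma \ref{lem:key}. It is a non-critical point of $Y$, and its $Y$-orbit is disjoint from $\Cl(\Gamma)$. Apply Lemma \ref{lem:wen} to $Y$, $y$ and $\cU$, and let $\kappa,T,\delta_0,\cU_1$ be the resulting data. Choose $\delta<\delta_0$ and an open neighborhood $V$ of $\Cl(\Gamma)$, and shrink $\cU_1$ to an open neighborhood of $Y$, so that
\[V\cap\bigcup_{t\in[0,T]}B(\phi_t^Z(y),\delta)=\emptyset\qquad\text{for all }Z\in\cU_1 .\]
Let $B_0$ be the open ball $B(y,\delta/\kappa)$. None of these choices depends on $n$.

By Lemmas \ref{lem:periodic}, \ref{lem:side} and \ref{lem:key}, we can now fix $n$ such that $\cA_n\cap B_0\ne\emptyset$ and
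\[Y_n\in\cU_1,\qquad P_n\cap O\neq\emptyset,\qquad\Cl(\Theta_n)\subset V,\qquad W^s(P_n)\cap B_0\neq\emptyset .\]
The four displayed properties persist for every $Z$ close to $Y_n$, with the continuations $P$ of $P_n$ and $\Theta$ of the transverse orbit $\Theta_n$. By the definition of $\cA_n$, we can choose such a $Z$ for which $W^u(\si_Z)$ also meets $B_0$.

Both $\si_Z$ and $P$ lie in $\Cl(\Theta)\subset V$. So there is $p\in W^u(\si_Z)$ whose backward orbit stays in $V$ and whose forward orbit meets $B_0$. Likewise, there is $q\in W^s(P)$ whose forward orbit stays in $V$ and whose backward orbit meets $B_0$. Lemma \ref{lem:wen} gives $Z'\in\cU$, equal to $Z$ on $V$, such that $q$ is on the forward orbit of $p$.

For $Z'$, the orbit $P$ is still hyperbolic of index $s-1$ and meets $O$. The orbit $\Theta$ is still a transverse intersection of $W^u(P)$ and $W^s(\si_{Z'})$. Finally, the orbit of $p$ lies in $W^u(\si_{Z'})\cap W^s(P)$. Thus \eqref{eq:cycle} holds, and Proposition \ref{prop:main} is proved. \qed

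\end{document}
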